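# All type II blow-up rates for the radial quintic wave equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all type II blow-up rates of radial solutions of $\Box u=u^5$ in $\mathbb R^{1+3}$. A function $\lambda$ occurs as the concentration scale if and only if $\sqrt\lambda$ is asymptotic to an $H^1$ function vanishing at the blow-up time. We parametrize the solutions themselves by their values at $x=0$, and prove the corresponding results for global non-scattering solutions. For smooth solutions we prove that either $\lambda\sim ct^{2k}$ with $k$ a positive integer, or $\lambda=O(t^\infty)$, and that every smooth monotone flat function occurs. This last construction also gives smooth type II blow-up for every odd energy-supercritical focusing power, and for equivariant wave maps and Yang–Mills fields in every supercritical dimension.

## 1. Introduction

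We study real radial solutions of
$$u_{tt}-\Delta u=u^5,\qquad x\in\mathbb R^3. \tag{1.1}$$
A solution satisfies Duhamel's formula, with $\vec u=(u,u_t)$ continuous in $\dot H^1\times L^2$ and $u\in L^5_{t,\rm loc}L^{10}_x$. Put $W(r)=(1+r^2/3)^{-1/2}$ and $W_\lambda=\lambda^{-1/2}W(\cdot/\lambda)$. Thus $\lambda$ is a length, the reciprocal of the parameter in [KS].

We say that $u$ *bubbles at* $t_*=0$ if it blows up as $t\downarrow0$ with $\vec u$ bounded. This is type II blow-up. We say that $u$ *bubbles at* $t_*=\infty$ if it is forward global and does not scatter. Apart from the local Cauchy theory and classical inequalities, we use only the following result.

**Theorem A** (Duyckaerts–Kenig–Merle [DKM]). *If $u$ bubbles at $t_*$, there are $J\ge1$, signs $\iota_j$ and scales $\lambda_J(t)\ll\dots\ll\lambda_1(t)\ll t$ such that*
$$\Big\|\vec u(t)-\vec u^{\,*}(t)-\sum_{j=1}^J\iota_j(W_{\lambda_j(t)},0)\Big\|_{\dot H^1\times L^2}\to0\qquad(t\to t_*).$$
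*Here $\vec u^{\,*}$ is a fixed element of $\dot H^1\times L^2$ if $t_*=0$, and a finite energy free wave if $t_*=\infty$.*

Shen [Sh] proved that $J=1$. Our estimates give a short independent proof (§4.5). We call $\lambda=\lambda_1$ the *scale* of $u$. It is defined up to the equivalence $\lambda\sim\tilde\lambda$, meaning $\lambda/\tilde\lambda\to1$.

### Previous results on the scale

- Krieger, Schlag and Tataru [KST] constructed blow-up with $\lambda=t^{1+\nu}$ for $\nu>1/2$. Krieger and Schlag [KS] reached all $\nu>0$.
- Donninger, Huang, Krieger and Schlag [DHKS] obtained $\lambda=t^{1+\nu}e^{\epsilon\sin\log t}$ for $\nu>3$ and small $\epsilon$.
- Jendrej [J] bounded $\lambda$ under regularity assumptions on $\vec u^{\,*}$.
- At $t_*=\infty$, Donninger and Krieger [DK] obtained $\lambda=t^\alpha$ for small $|\alpha|$. Pillai [P] obtained a larger class, including oscillating scales.
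- Kadar [Ka] constructed solutions that are smooth up to the light cone with $\lambda\sim t^{2k}$, for every integer $k\ge1$. He also treated an exponential rate. He showed that the quantization of smooth rates, which is expected for one bubble, fails for non-radial multi-bubbles.

To my knowledge, neither the set of possible scales nor the quantization of smooth radial blow-up was known.

### New results

Call $\mu$ *admissible at* $t_*$ if it is positive and locally absolutely continuous near $t_*$, if $\mu'\in L^2$ near $t_*$, and, when $t_*=0$, if $\mu(0+)=0$.

**Theorem 1 (all rates).** *Let $t_*\in\{0,\infty\}$. A positive function $\lambda$ is the scale of a radial solution bubbling at $t_*$ if and only if $\lambda\sim\mu^2$ for some admissible $\mu$.*

For any radial solution, $u(t,0):=\lim_{r\to0}u(t,r)$ exists for a.e. $t$ (§2). For an interval $I$ put
$$\Delta_I=\{(t,r):r>0,\ [t-r,t+r]\subset I\}.$$

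**Theorem 2 (all solutions).** *A function $g$ coincides near $t_*$ with $u(\cdot,0)$, for some radial solution $u$ bubbling at $t_*$, if and only if*
$$g=\pm\frac1\mu+h,\qquad \mu\text{ admissible},\quad h\in L^2\text{ near }t_*.$$
*The scale of $u$ is then $\mu^2$, and $g|_I$ determines $u$ on $\Delta_I$.*

So $u\mapsto u(\cdot,0)$ is a bijection from germs of radial type II singularities inside the light cone onto an explicit set of functions.

Here are some consequences of Theorem 1.

- By Hardy's inequality, every scale satisfies $\int\lambda(t)t^{-2}\,dt<\infty$ near $t_*$. So the known condition $\lambda\ll t$ is not sufficient: $t|\log t|^{-\beta}$ occurs exactly when $\beta>1$.
- At $t_*=0$, the scale $t^{1+\nu}e^{A\sin\log t}$ occurs for all $\nu>0$ and all $A$.
- At $t_*=\infty$, the scale $t^\alpha$ occurs exactly when $\alpha<1$. The scale $e^{-t}$ also occurs.

Call $\lambda\in C^\infty(\mathbb R)$ a *flat rate* if it is nondecreasing and vanishes exactly on $(-\infty,0]$. Flat rates can tend to zero arbitrarily fast.

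**Theorem 3 (smooth solutions).**

(a) *Let $u$ be a radial type II blow-up solution that is $C^\infty$ on $(0,t_0]\times\mathbb R^3$. Then either $\lambda(t)\sim ct^{2k}$ for some $c>0$ and some integer $k\ge1$, or $\lambda(t)=O(t^N)$ for every $N$.*

(b) *Every flat rate is the scale of a radial type II blow-up solution with $C_c^\infty$ data.*

Part (a) assumes no closeness to the ground state, and by [Ka] every $k$ occurs. A dichotomy of this kind was obtained for the Calogero–Moser derivative NLS in [JKKK].

Part (b) is a case of a general phenomenon. Consider the following equations in $n$ space dimensions.

- **(NLW)** $u_{tt}-\Delta u=u^p$, where $n\ge3$ and $p\ge\frac{n+2}{n-2}$ is an odd integer. Put $a=\frac2{p-1}$.
- **(WM)** $\psi_{tt}-\psi_{rr}-\frac{n-1}r\psi_r+\frac{n-1}{2r^2}\sin2\psi=0$, where $n\ge2$ (co-rotational wave maps into $S^n$). Put $a=1$.
- **(YM)** $\psi_{tt}-\psi_{rr}-\frac{n-3}r\psi_r+\frac{n-2}{r^2}\psi(1-\psi)(2-\psi)=0$, where $n\ge5$ (equivariant Yang–Mills). Put $a=2$.

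In each case write $\psi=r^au$. Let $\Psi$ be the regular stationary solution with $r^{-a}\Psi\to1$ as $r\to0$.

**Theorem 4.** *For each of these equations and each flat rate $\lambda$, there are $t_0,r_0>0$ and a solution on $0<t\le t_0$, with $u$ smooth and compactly supported in space, such that*
$$u(t,0)=\lambda(t)^{-a},\qquad|\psi(t,r)-\Psi(r/\lambda(t))|\le C_\epsilon r^{2-\epsilon}\quad(r\le r_0,\ \epsilon>0).$$

Supercritical blow-up by concentration of a stationary solution was known for (NLW) with $n\ge11$ and $p$ above the Joseph–Lundgren exponent [C], and for (WM) with $n\ge7$ [GIN]. Theorem 4 removes these restrictions. It covers, for example, wave maps $\mathbb R^{1+3}\to S^3$. This contrasts with the nonexistence results for the supercritical heat equation below the Joseph–Lundgren exponent [MM].

### Method

Seen from outside, a concentrated bubble changes the boundary condition for $ru$ at $r=0$ from Dirichlet to Neumann, and the boundary value is $\sqrt{3\lambda}$. Boundary values of finite energy Neumann waves are exactly the $\dot H^1$ functions. This explains Theorem 1.

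To construct solutions we use the classical device of evolving in $r$ instead of $t$. In that direction the unstable mode and the resonance of $W$ cause no difficulty. For the converse we use an exact first-order factorization outside the bubble, analogous to the Bogomolny factorization for wave maps (see [RS]).

The use of the maximal function for radial waves goes back to [KM]. A scale depending on a null coordinate appears in [Ka]. Section 6 combines elliptic corrections as in [KST] with a Fuchsian argument in the spirit of [KL].

## 2. Preliminaries

Put $w=ru$, $s=t-r$ and $v=t+r$. We write $w[s,v]$ for $w$ in null coordinates. Equation (1.1) becomes
$$w_{rr}-w_{tt}=-r^{-4}w^5,\qquad\text{that is,}\qquad4\partial_s\partial_vw=r^{-4}w^5.\tag{2.1}$$
The energy norm is a constant multiple of $\|(w_r,w_t)\|_{L^2(dr)}$, and $|w|\le\sqrt r\,\|w_r\|_2$.

Let $Q(m,r)=rm(m^4+r^2/3)^{-1/2}$, so that $Q(m,r)=rW_{m^2}(r)$ for $m>0$. Then $Q_r=m^5(m^4+r^2/3)^{-3/2}$ and $Q(m,\infty)=\sqrt3\,m$. Direct computation gives
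$$Q_{rr}=-r^{-4}Q^5,\qquad mQ_m=Q-2rQ_r,\qquad rQ_r^2-QQ_r+\frac{Q^6}{3r^3}=0.\tag{2.2}$$
With $\ell=m^2+r$ we also have
$$|Q_m-\sqrt3|\lesssim m^4\ell^{-2},\qquad|Q_{rm}|\lesssim m^4\ell^{-3},\qquad|Q_{mm}|\lesssim|m|^3\ell^{-2}.\tag{2.3}$$

For functions $f(t)$ and $S(t,r)$ define
$$Af(t,r)=\frac1{2r}\int_{t-r}^{t+r}f,\qquad TS(t,r)=\frac1{2r}\iint_{\Delta_{[t-r,t+r]}}S,\qquad L_\pm S(\tau)=\int_0^\infty|S(\tau\pm r,r)|\,dr.$$
Functions are extended by zero where they are undefined. The function $\eta=r(Af+TS)$ solves $\eta_{rr}-\eta_{tt}=S$ with $(\eta,\eta_r)=(0,f)$ at $r=0$.

Let $\mathcal M$ be the uncentered maximal function. Then
$$|TS|\le A(L_+S),\qquad r|Af|^2\le\|f\|_2^2,\qquad|Af(t,r)|\le\mathcal Mf(\tau)\ \text{ if }|\tau-t|\le r.\tag{2.4}$$
On every characteristic, and on every line $t=\text{const}$, Hardy's inequality gives
$$\int|Af|^2dr\lesssim\|f\|_2^2,\qquad\text{hence}\qquad\int r|Af|^4dr\lesssim\|f\|_2^4.\tag{2.5}$$
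By (2.4), $\int|Af|^{10}r^2dr\lesssim(\mathcal Mf(t))^4\|f\|_2^6$. Hence $\|Af\|_{L^5L^{10}}\lesssim\|f\|_2$.

Let $u$ be a solution on a compact interval $I$. Then $ru^5\in L^1_tL^2_r$, so $L_\pm(ru^5)\in L^2$ by Minkowski's inequality. By d'Alembert's formula, $w_r\pm w_t$ is absolutely continuous on almost every line $t\pm r=\sigma$, and its supremum on that line is an $L^2$ function of $\sigma$. The two quantities have a common value $g\in L^2(I)$ at $r=0$, and
$$u=Ag-T(ru^5)\quad\text{on }\Delta_I.\tag{2.6}$$
If $L_+S\in L^2$, then $TS(t,r)\to0$ as $r\to0$ for a.e. $t$. To see this, apply (2.4) and Lebesgue's differentiation theorem to $1_{r<r_0}S$, and let $r_0\to0$. Thus $g=u(\cdot,0)$.

When $u$ is approximated on $I$ by smooth solutions, the suprema along characteristics of the differences of $w_r\pm w_t$ tend to zero in $L^2$. This justifies the traces, chain rules and integrations by parts below, both on characteristics and on Lipschitz curves $r=\rho(t)$ with $|\rho'|\le1/10$.

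**Lemma 2.1.** *Two solutions on $I$ with the same $g$ agree on $\Delta_I$.*

*Proof.* We may assume $I$ is compact. By (2.6), $|u_1|+|u_2|\le A\phi$ for some $\phi\in L^2(I)$. Suppose $|u_1-u_2|\le Af$ on $\Delta_{I'}$, where $I'\subset I$. Then (2.4)–(2.6) give
$$|u_1-u_2|\le C\|\phi\|_{L^2(I')}^4A(\mathcal Mf)\quad\text{on }\Delta_{I'}.$$
Iterating gives $u_1=u_2$ on $\Delta_{I'}$ for all sufficiently short $I'$. So the solutions agree for $r\le r_0$, for some $r_0>0$. For $r\ge r_0$ they are bounded, and Gronwall's inequality in $r$, applied to (2.6), finishes the proof. ∎

## 3. Construction of solutions

**Proposition 3.1.** *There is $\delta_0>0$ with the following property. Let $\mu:\mathbb R\to[0,\infty)$ be locally absolutely continuous, and suppose $\delta:=\|\mu'\|_2+\|h\|_2\le\delta_0$. On every interval where $\mu>0$ there is a radial solution with $u(t,0)=1/\mu(t)+h(t)$. Moreover, there is $\phi$ with $\|\phi\|_{L^2(\mathbb R)}\lesssim\delta$ such that*
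$$\big\|\big(w_r(t)-Q_r(\mu(t),\cdot),\,w_t(t)\big)\big\|_{L^2(0,R)}\le\|\phi\|_{L^2(t-R,t+R)}\qquad(0<R\le\infty).\tag{3.1}$$

*Proof.* **Step 1: the approximate solution.** Put
$$m(t,r)=\tfrac12\big(\mu(t-r)+\mu(t+r)\big),\qquad U=Q(m,r)/r.$$
For $|\tau-t|\le r$ we have $|m-\mu(\tau)|\le2rA|\mu'|\le\delta\sqrt{2r}$. Therefore
$$\ell\simeq\mu(\tau)^2+r,\qquad|U-Q(\mu(\tau),r)/r|\lesssim A|\mu'|.\tag{3.2}$$
Since $m_{tt}=m_{rr}$, the error is
$$E:=(\partial_r^2-\partial_t^2)(rU)+rU^5=Q_{rm}\,\big(\mu'(v)-\mu'(s)\big)-Q_{mm}\,\mu'(s)\mu'(v).$$
Let $k=m^4/\ell^3$. By (2.3),
$$|E|\lesssim k\big(|\mu'(s)|+|\mu'(v)|\big)+k^{1/2}|\mu'(s)\mu'(v)|.$$
On either characteristic from $(\tau,0)$,
$$k\lesssim\frac{\mu(\tau)^4}{(\mu(\tau)^2+r)^3}+r(A|\mu'|)^4,$$
so $\int k\,dr\lesssim1$ by (2.5). Schur's test for the kernel $k[s,v]$, together with Cauchy–Schwarz for the last term of $E$, gives
$$\|L_\pm E\|_2\lesssim\delta.\tag{3.3}$$
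We seek $u=U+z$ on the whole half-plane $r>0$, where
$$z=Ah-TS,\qquad S=E+r\big((U+z)^5-U^5\big).\tag{3.4}$$

**Step 2: a weight.** Put
$$\mu_*(t,r)=\min_{[t-r,t+r]}\mu,\qquad\theta=\frac r{r+\mu_*^2}\in(0,1],\qquad U_*=Q(\mu_*,r)/r.$$
By (3.2), $U\lesssim U_*+A|\mu'|$. The maximum of $\theta$ on $\Delta_{[t-r,t+r]}$ is $\theta(t,r)$. Along a characteristic, $\mu_*$ is nonincreasing in $r$. So $\theta$ is nondecreasing, and almost everywhere
$$\frac{d\theta}{dr}\ge\frac{\mu_*^2}{(r+\mu_*^2)^2}\gtrsim rU_*^4.$$
Suppose $0\le V\lesssim U_*^4+(A\phi_0)^4$ and $\Lambda\ge1$. Then along any characteristic
$$\int_0^RrVe^{\Lambda\theta}dr\lesssim\big(\Lambda^{-1}+\|\phi_0\|_2^4\big)\,e^{\Lambda\theta}\big|_{r=R}.\tag{3.5}$$
Foliate $\Delta_{[t-r,t+r]}$ by characteristics and use (2.4). For $f\ge0$ this gives
$$T(rVe^{\Lambda\theta}Af)\lesssim\big(\Lambda^{-1}+\|\phi_0\|_2^4\big)e^{\Lambda\theta}A(\mathcal Mf).\tag{3.6}$$

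**Step 3: the fixed point.** Let $\mathcal X$ be the space of continuous functions on $r>0$ with finite norm
$$\|z\|_{\mathcal X}=\inf\{\|f\|_2:f\ge0,\ |z|\le e^{\Lambda\theta}Af\}.$$
It is complete, because the majorants of an absolutely convergent series can be summed. By (3.3), $\|Ah-TE\|_{\mathcal X}\le C_1\delta$, with $C_1$ independent of $\Lambda$.

Let $z_1,z_2$ lie in the ball of radius $2C_1\delta$. Then $|(U+z_1)^5-(U+z_2)^5|\le V|z_1-z_2|$, with $V$ as in Step 2 and $\|\phi_0\|_2\lesssim e^\Lambda\delta$. By (3.6), the map in (3.4) has Lipschitz constant $O(\Lambda^{-1}+e^{4\Lambda}\delta^4)$. Choose $\Lambda$ large and then $\delta_0$ small. The map is then a contraction of the ball, and we obtain $z$.

**Step 4: the energy bound.** By (3.3) and (3.5), $f_1:=|h|+L_+S+L_-S$ has $L^2$ norm $O(\delta)$. Integration along characteristics gives
$$|(\partial_r\pm\partial_t)(rz)|\le f_1(t\pm r).$$
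Since $|Q_m|\lesssim1$ and $|Q_{rm}|\lesssim1/r$, we also have
$$|(\partial_r\pm\partial_t)(rU)-Q_r(\mu(t),r)|\lesssim|\mu'(t\pm r)|+A|\mu'|.$$
With Hardy's inequality these bounds give (3.1).

On a compact interval where $\mu>0$, the difference $u-W_{\mu(t)^2}$ is dominated by $Af$ for some $f\in L^2$. Hence $u\in L^5L^{10}$ there. The function $w$ vanishes at $r=0$, has bounded energy, and solves (2.1) with source in $L^1L^2$. By uniqueness for the linear wave equation, $u$ is a solution in the Duhamel sense. Finally, as $r\to0$ we have $U\to1/\mu$, $Ah\to h$ and $TS\to0$ for a.e. $t$. ∎

**Sufficiency in Theorems 1 and 2.** Let $\mu$ be admissible and $h\in L^2$. Restrict them to a neighbourhood of $t_*$ on which $\delta\le\delta_0$. Extend $\mu$ continuously by constants, and $h$ by zero. Proposition 3.1 gives a solution on $(0,\infty)$ with bounded energy norm.

By Cauchy–Schwarz, $\mu^2=o(t)$ as $t\to t_*$. The right side of (3.1) with $R=t/2$ tends to zero. If $t_*=0$, energy therefore concentrates and $u$ blows up. If $t_*=\infty$, then $u$ does not scatter, because the energy of a free wave in $r<t/2$ tends to zero. Comparing (3.1) with Theorem A shows that $u$ has exactly one bubble, of scale $\mu^2$. The other sign is obtained from $-u$. ∎

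## 4. The structure of an arbitrary bubbling solution

Let $u$ bubble at $t_*$. We do not assume $J=1$. Write $\lambda=\lambda_J$ for the smallest scale, and assume $\iota_J=1$.

Fix a large number $K$ and put $\kappa=1/K$. In §§4–5, $C$ depends only on the bound for $\|\vec u\|$ near $t_*$, while $C_K$ may also depend on $K$. All times are close to $t_*$, depending on $K$. The symbol $o(1)$ refers to $t\to t_*$ with $K$ fixed.

Theorem A gives
$$w=\sum_j\iota_jQ(\sqrt{\lambda_j},r)+o(\sqrt r)\ \text{ uniformly for }r\le t,\qquad\|w_t\|_{L^2(r<t/2)}\to0.\tag{4.1}$$
For $t_*=\infty$ we used that a radial free wave satisfies $\sup_r\sqrt r\,|u^*|\to0$ and has vanishing energy in $r<t/2$. Both facts follow by density from the case of $C_c^\infty$ data.

### 4.1. A curve around the innermost bubble

**Lemma 4.1.** *For each $j$ and $L$, we have $\lambda_j(t')/\lambda_j(t)\to1$ uniformly for $|t'-t|\le L\lambda_j(t)$.*

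*Proof.* Take sequences $t_n,t_n'$ as in the statement, and any $\sigma_n$ with $\lambda_j(t_n)\lesssim\sigma_n=o(t_n)$. By the bound on $w_t$ in (4.1),
$$\sigma_n^{-1/2}\big(w(t_n,\sigma_n\cdot)-w(t_n',\sigma_n\cdot)\big)\to0\quad\text{in }L^2_{\rm loc}.$$
Along a subsequence, each of the two rescaled functions converges. Its limit is $\iota_iQ(\sqrt c,\cdot)$ if some $\lambda_i/\sigma_n\to c\in(0,\infty)$ at the corresponding times, and is zero otherwise. So the scales that are $\gtrsim\lambda_j(t_n)$ are asymptotically the same at $t_n$ and at $t_n'$. Since the scales are ordered, the $j$-th ones agree. ∎

Define
$$\rho(t)=\inf_{t'}\big(K\lambda(t')+|t-t'|/10\big),\qquad\Gamma=\{r=\rho(t)\}.$$
Then $|\rho'|\le1/10$. Only $|t'-t|\le10K\lambda(t)$ matters in the infimum, so $\rho\sim K\lambda$ by Lemma 4.1.

Choose $c_0>0$ so that $Q_m\ge1$ when $m^2\le c_0r$. If $w^2\le c_0r$, there is a unique $m=m(w,r)$ in this range with $Q(m,r)=w$, and $|m|\simeq|w|$. Let
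$$q(w,r)=Q_r(m(w,r),r).$$
This is the slope of the soliton tail through the point $(r,w)$. By (2.2) and (2.3),
$$q_r+qq_w=-r^{-4}w^5,\qquad|q|\lesssim|w|^5r^{-3},\qquad|q_w|\lesssim w^4r^{-3}.$$
Put $P=w_r-q(w,r)$ and $P_\pm=P\pm w_t$. Equation (2.1) becomes the exact system
$$(\partial_r+\partial_t)P_-=-q_wP_+,\qquad(\partial_r-\partial_t)P_+=-q_wP_-.\tag{4.2}$$

On $\Gamma$, (4.1) gives $w/\sqrt r\to Q(\sqrt\kappa,1)$. So we may define
$$\mu(t)=m\big(w(t,\rho(t)),\rho(t)\big),\qquad F(t)=\big(|P_+|+|P_-|\big)(t,\rho(t)).$$
Then $\mu^2/\rho\to\kappa$. Differentiating $w=Q(\mu,\rho)$ along $\Gamma$, we obtain
$$\mu^2\sim\lambda,\qquad Q_m\mu'=w_t+\rho'P,\qquad|\mu'|\le CF.\tag{4.3}$$
We will show that $F\in L^2$ near $t_*$.

### 4.2. Outside the curve

**Lemma 4.2.** *There is $c_1>0$, independent of $K$, such that on every characteristic segment $\gamma$,*
$$\int_\gamma\Big(\dot w^2+\frac{w^2}{r^2}\Big)dr\le C+C\int_{\gamma\cap\{w^2>c_1r\}}\frac{dr}r,$$
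*where $\dot w=dw/dr$ along $\gamma$.*

*Proof.* We may assume that $\gamma$ stays away from the axis. The energy identity in the region between $\gamma$ and the axis, bounded by two time slices, gives
$$\int_\gamma\dot w^2\le C+\frac13\int_\gamma w^6r^{-4}.$$
Hardy's inequality and $w^2\le Cr$ give $\int_\gamma w^2r^{-2}\le C+4\int_\gamma\dot w^2$. Finally,
$$w^6r^{-4}\le c_1^2w^2r^{-2}+Cr^{-1}1_{\{w^2>c_1r\}},$$
and the first term is absorbed if $c_1$ is small. ∎

Call a compact interval $I$ *good* if $w^2\le10\kappa r$ on $\Omega_I:=\Delta_I\cap\{r\ge\rho(t)\}$. Let $e_I$ be the $L^2(dt)$ norm of $F$ on $\Gamma\cap\Delta_I$.

A characteristic that meets $\Omega_I$ does so in a segment joining $\Gamma$ to a side of $\Delta_I$. Let $O_-(s)$ be the oscillation of $P_-$ on the segment with given $s$. Let $O_+(v)$ be the oscillation of $P_+$ on the segment with given $v$.

**Lemma 4.3.** *If $K$ is large and $I$ is good, then*
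$$\|O_-\|_2+\|O_+\|_2\le C\kappa e_I,\qquad e_I\le C.$$

*Proof.* By Lemma 4.2, on every characteristic segment in $\Omega_I$,
$$\int w^4r^{-3}dr\le10\kappa\int w^2r^{-2}dr\le C\kappa.\tag{4.4}$$
By Schur's test, the kernel $1_{\Omega_I}|q_w|$ in the variables $(s,v)$ has $L^2$ operator norm at most $C\kappa$. Integrating (4.2) gives
$$\|O_\mp\|_2\le C\kappa\big(e_I+\|O_\pm\|_2\big).$$
These norms are finite by §2, so the first claim follows.

On the side $v=\max I$ we have $P_-=\dot w-q$. On the side $s=\min I$ we have $P_+=\dot w-q$. Since $|q|\le C|w|/r$, Lemma 4.2 bounds both in $L^2$ by $C$. Hence $e_I\le C+C\kappa e_I$. ∎

### 4.3. Inside the curve

Put $\omega(\tau)=\|F\|_{L^2(|t-\tau|\le4\rho(\tau))}$. For $a<b$ put $[a,b]^*=[a-4\rho(a),\,b+4\rho(b)]$. Since $|\rho'|\le1/10$, Fubini's theorem gives
$$\int_a^b\omega^2\,\frac{d\tau}\rho\le C\int_{[a,b]^*}F^2.\tag{4.5}$$

**Lemma 4.4.** *With $g=u(\cdot,0)$,*
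$$\big\|\big(w_r(\tau)-Q_r(\mu(\tau),\cdot),\,w_t(\tau)\big)\big\|_{L^2(0,\rho(\tau))}+\|g-1/\mu\|_{L^2(|t-\tau|\le\rho(\tau))}\le C_K\,\omega(\tau).$$

*Proof.* The statement is scale invariant, so assume $\rho(\tau)=1$. Let
$$B=\{0<r\le\rho(t),\ |t-\tau|\le2+r\}.$$
In $B$ we have $|t-\tau|\le4$ and $r\le2$. The two characteristics from a point of $B$, followed in the direction of increasing $r$, stay in $B$ until they reach $\Gamma$.

Put $U=W_{\mu(\tau)^2}$, $z=u-U$ and $d=rz$. Then $U\le C_K$. By (4.1), (4.3) and Lemma 4.1, $\sup_B\sqrt r\,|z|=o(1)$. Moreover
$$d_{rr}-d_{tt}+5U^4d=N,\qquad|N|\le C_K\,r\big(|z|+z^4\big)|z|.$$
By (4.3), $|\mu(t)-\mu(\tau)|\le C\omega(\tau)$ for $|t-\tau|\le4$. On $\Gamma$ we have
$$d=Q(\mu(t),r)-Q(\mu(\tau),r),\qquad d_t=w_t,\qquad d_r=P+Q_r(\mu(t),r)-Q_r(\mu(\tau),r).$$
So on $\Gamma\cap B$ both $\|d\|_\infty$ and $\|(d_t,d_r)\|_2$ are at most $C_K\omega(\tau)$.

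Let $f_\pm(\sigma)$ be the supremum of $|d_r\pm d_t|$ on $B\cap\{t\pm r=\sigma\}$. Put $f=f_++f_-$, which lies in $L^2$ by §2. Solve inward from $\Gamma$. D'Alembert's formula and Gronwall's inequality in $r$ bound $\sup_B|d|$, and integration along characteristics then bounds $f$. The result is
$$\|f\|_2\le C_K\big(\omega(\tau)+\|L_+(1_BN)\|_2+\|L_-(1_BN)\|_2\big).$$

Every point of $B$ is joined to the axis by a characteristic within $B$. Integrating $d$ along it gives $|z|\le Af$.

In $B$, the set $\{w^2>c_1r\}$ lies in $\{r\ge1/C_K\}$. So Lemma 4.2 gives $\int z^2dr\le C_K$ on characteristics in $B$. Together with $\sup_B\sqrt r|z|=o(1)$, this shows that $\int r(|z|+z^4)\,dr=o(1)$ on them. By (2.4), $L_\pm(1_BN)\le o(1)\mathcal Mf$. Absorbing these terms gives $\|f\|_2\le C_K\omega(\tau)$.

This bounds the first norm in the lemma. It also bounds $g-1/\mu(\tau)=d_r(\cdot,0)$. Finally, $|1/\mu(t)-1/\mu(\tau)|\le C_K\omega(\tau)$. ∎

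### 4.4. The boundary condition imposed by the bubble

**Lemma 4.5.** *Let $a<b$ and $e=\|F\|_{L^2([a,b]^*)}$. With $P_\pm$ evaluated on $\Gamma$,*
$$\Big|\int_a^b\big[(1+\rho')P_+^2-(1-\rho')P_-^2\big]dt\Big|\le C_K\big(\omega(a)^2+\omega(b)^2\big),\tag{4.6}$$
$$\Big|\sqrt3\big(\mu(b)-\mu(a)\big)+\int_a^b(1-\rho')P_-\,dt\Big|\le C\kappa^2\int_a^bF+C_K(e+e^2)\max_{[a,b]}\mu.\tag{4.7}$$

*Proof.* Consider the state equal to $(w,w_t)$ for $r<\rho(t)$ and to $(Q(\mu(t),\cdot),0)$ for $r>\rho(t)$. Let $\mathcal E(t)$ be its energy, computed with the density $\frac12(w_t^2+w_r^2)-\frac16w^6r^{-4}$. The solitons are critical points of the energy and all have the same energy $\mathcal E_0$. So Lemma 4.4 gives $|\mathcal E(t)-\mathcal E_0|\le C_K\omega(t)^2$.

Let $\Theta(w,r)$ be the energy on $(r,\infty)$ of the soliton tail through $(r,w)$. Integration by parts gives $\Theta_w=-q$. Differentiation along the tail then gives $\Theta_r=\frac12q^2+\frac16w^6r^{-4}$. Hence
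$$\mathcal E'=w_tP+\tfrac12\rho'(P^2+w_t^2)=\tfrac14\big[(1+\rho')P_+^2-(1-\rho')P_-^2\big].$$
This proves (4.6).

For (4.7), put
$$Z=rw_r-\tfrac12w,\qquad H=\tfrac12rw_r^2-\tfrac12ww_r+\tfrac16w^6r^{-3}.$$
Multiplying (2.1) by $Z$ gives the Pohozaev identity
$$\partial_t(w_tZ)=\partial_r\big(H+\tfrac12rw_t^2\big)-w_t^2.$$
On $\Gamma$, (2.2) gives
$$Z=-\tfrac12\mu Q_m+\rho P,\qquad H=-\tfrac12\mu Q_mP+\tfrac12\rho P^2.$$
Let $\Pi(t)=\int_0^{\rho(t)}w_tZ\,dr$. By Lemma 4.4,
$$|\Pi|\le C_K\rho\,\omega,\qquad\big|\Pi'+\tfrac12\mu Q_m(P+\rho'w_t)\big|\le C_K(\rho F^2+\omega^2).$$
Divide by $\mu$ and integrate by parts. Since $\rho\sim K\mu^2$, we have
$$|\Pi|/\mu\le C_K\mu\omega,\qquad|\Pi\mu'|/\mu^2\le C_K\,\omega F\le C_K\,\mu\,(F^2+\omega^2/\rho).$$
With (4.5) this yields
$$\Big|\int_a^bQ_m(P+\rho'w_t)\,dt\Big|\le C_K(e+e^2)\max_{[a,b]}\mu.$$
By (4.3), $Q_m\mu'=(P+\rho'w_t)-(1-\rho')P_-$. Also $Q_m=\sqrt3+O(\kappa^2)$ on $\Gamma$. This proves (4.7). ∎

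Now let $I$ be good, let $\bar v=\max I$, and suppose that the arc of $\Gamma$ over $[a,b]^*$ lies in $\Delta_I$. Put $s_a=a-\rho(a)$ and $s_b=b-\rho(b)$. On $\Gamma$ we have $ds=(1-\rho')\,dt$. Use Lemma 4.3 to move the integral in (4.7) to the side $v=\bar v$, and recall that $P_-=-2\partial_sw-q$. We obtain the *modulation law*
$$\Big|\sqrt3\big(\mu(b)-\mu(a)\big)-\int_{s_a}^{s_b}(2\partial_sw+q)[s,\bar v]\,ds\Big|\le C\kappa|I|^{1/2}e_I+C_K(e_I+e_I^2)\max_{[a,b]}\mu.\tag{4.8}$$

### 4.5. There is only one bubble

Suppose $J\ge2$. Take $\tau_n\to t_*$. Translate and rescale so that $\tau_n=0$ and $\lambda_{J-1}(\tau_n)=1$, and let $I=[-\kappa,\kappa]$. By (4.1) and Lemma 4.1, $\rho$ and $\mu$ tend to zero uniformly on $I$, and on $\Delta_I$
$$w=\pm Q(1,r)+Q(\sqrt\lambda,r)+o(\sqrt r).$$
On $\Omega_I$ this gives $|w|/\sqrt r\le(1+\sqrt3)\sqrt\kappa+o(1)$. So $I$ is good, and $e_I\le C$.

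Apply (4.8) with $a=-\kappa/2$ and $b=\kappa/2$, and let $n\to\infty$. The absolute value of the integral of $2\partial_sw$ tends to
$$2\big(Q(1,3\kappa/4)-Q(1,\kappa/4)\big)=\kappa+O(\kappa^3).$$
The integral of $q$ is $O(\kappa^3)$. Hence $\kappa\le C\kappa^{3/2}$, which is false for large $K$. Thus $J=1$.

### 4.6. Necessity in Theorems 1 and 2

Since $J=1$, (4.1) gives $w^2/r\le3\kappa+o(1)$ for $\rho(t)\le r\le t$. So every compact interval sufficiently near $t_*$ is good.

Let one endpoint of $I$ tend to $t_*$. Since $\rho=o(t)$, the bound $e_I\le C$ shows that $F\in L^2$ near $t_*$. By (4.3), $\mu$ is admissible and $\lambda\sim\mu^2$.

Square the second estimate of Lemma 4.4, integrate against $d\tau/\rho(\tau)$, and use (4.5). This gives $g-1/\mu\in L^2$ near $t_*$.

Together with §3 and Lemma 2.1, this proves Theorems 1 and 2. ∎

## 5. Quantization: proof of Theorem 3(a)

We keep the notation of §4, with $t_*=0$. Fix a small $v_1=v_1(K)\le1$ and define
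$$\Sigma=\{0\le s\le v/3,\ 0<v\le v_1\},\qquad X(\tau)=\tau^{-1/2}\|F\|_{L^2(0,\tau)},\qquad Y(v)=\sup_{0\le s\le v/3}|\partial_sw[s,v]|.$$
The region $\Sigma$ lies outside $\Gamma$. On it $r\simeq v$, and $w$ is smooth, including at $s=0$. We use the results of §4 with $I=[\epsilon,\tau]$ and let $\epsilon\to0$. Note that $e_I\le\sqrt\tau X(\tau)$.

**Step 1: two inequalities.** By (4.3), $\mu(t)\le C\int_0^tF$. Outside $\Gamma$, the function $m(w,r)$ satisfies $2\partial_vm=P_+/Q_m$. Integrating from $\Gamma$ and using Lemma 4.3 gives
$$\max_{(0,t]}\mu\le CtX(t),\qquad|w[s,v]|\le CvX(v)\quad\text{on }\Sigma.\tag{5.1}$$

By (4.5) and $\rho=o(t)$, there is $b\in[\tau,2\tau]$ with $\omega(b)^2\le o(1)\,\tau X(6\tau)^2$. Also $\omega(a)\to0$ as $a\to0$. Thus (4.6) gives
$$\|F\|_{L^2(0,\tau)}\le C\|P_-|_\Gamma\|_{L^2(0,2\tau)}+o(1)\sqrt\tau X(6\tau).$$
Use Lemma 4.3 to compare $P_-|_\Gamma$ with $P_-[s,6\tau]$ for $0<s\le2\tau$. At these points $|q|\le C\kappa^2X(6\tau)$, by (5.1). After decreasing $v_1$, we obtain
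$$X(\tau)\le CY(6\tau)+C\kappa X(6\tau)\qquad(6\tau\le v_1).\tag{5.2}$$
Iterating (5.2) shows the following. If $\beta\ge0$ and $K$ is large depending on $\beta$, then
$$\limsup_{\tau\to0}\tau^{-\beta}X(\tau)\le C6^\beta\limsup_{v\to0}v^{-\beta}Y(v).\tag{5.3}$$

**Step 2: the start of an induction.** Consider the statements
$$(\mathrm H_k)\qquad\partial_s^jw=O(v^{k-j})\ \text{ on }\Sigma,\quad\text{for every }j\ge0.$$
They do not depend on $K$, since only small $v$ matters.

Integrate (2.1) from $v_1$ down to $v$. By (5.1) and (4.4),
$$Y(v)\le Y(v_1)+C\kappa\sup_{[v,v_1]}X.$$
For large $K$, this and (5.2) show that $X$ and $Y$ are bounded. Hence $w=O(v)$ on $\Sigma$.

For $j\ge1$ we have
$$4\partial_v\partial_s^jw=\partial_s^{j-1}(r^{-4}w^5).\tag{5.4}$$
If the bounds in $(\mathrm H_1)$ hold below order $j$, the right side is $O(v^{2-j})$. Integration from $v_1$ then gives the bound at order $j$. So $(\mathrm H_1)$ holds.

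**Step 3: the inductive step.** Assume $(\mathrm H_k)$, with $k\ge1$. The right side of (5.4) is $O(v^{5k-3-j})$, hence $O(v^{k+1-j})$.

For $j\ge k+1$, integration from $v_1$ gives $\partial_s^jw=O(v^{k+1-j})$.

For $1\le j\le k$, the right side of (5.4) is integrable at $v=0$. So $\partial_s^jw[0,v]=c_j+O(v^{k+2-j})$ for some constants $c_j$. By $(\mathrm H_k)$, $c_j=0$ for $j<k$.

Put $c=c_k/k!$, which is independent of $K$. Taylor's formula in $s$ gives
$$\partial_s^j(w-cs^k)=O(v^{k+1-j})\quad\text{on }\Sigma,\qquad j\ge1.\tag{5.5}$$

*Suppose $c=0$.* Then $Y=O(v^k)$. For large $K$, (5.3) gives $X=O(\tau^k)$. By (5.1), $\mu=O(t^{k+1})$ and $w=O(v^{k+1})$. With (5.5), this proves $(\mathrm H_{k+1})$.

*Suppose $c\ne0$.* Then (5.3) gives $\limsup\tau^{1-k}X(\tau)\le C_k|c|$, uniformly for large $K$. Apply (4.8) with $I=[a/2,6t]$ and $b=t$, and let $a\to0$.

By (5.5), the integral of $2\partial_sw$ is $2ct^k+o(t^k)$. The integral of $q$ is at most $C\kappa^2tX(6t)$ in absolute value. The last term of (4.8) is $o(t^k)$, because $e_I\to0$ and $\max\mu=O(t^k)$. Since $\mu\sim\sqrt\lambda$, we get
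$$\limsup_{t\to0}\big|t^{-k}\sqrt{3\lambda(t)}-2c\big|\le C_k'|c|\,\kappa.$$
The left side does not depend on $K$. Letting $K\to\infty$ gives $\lambda\sim\frac43c^2t^{2k}$.

If the case $c\ne0$ never occurs, then $\lambda=O(t^N)$ for every $N$. ∎

## 6. Flat rates: proofs of Theorems 4 and 3(b)

The notation of this section is independent of §§2–5, except for $\Delta_I$.

### 6.1. The stationary solution

Let $D=r\partial_r$. Each equation has the form
$$r^2\psi_{tt}=D^2\psi+\beta D\psi+G(\psi),\tag{6.1}$$
with the following data.

| Equation | $\beta$ | $G(\psi)$ |
|---|---|---|
| NLW | $n-2-2a$ | $\psi^p-a(a+\beta)\psi$ |
| WM | $n-2$ | $-\frac{n-1}2\sin2\psi$ |
| YM | $n-4$ | $-(n-2)\psi(1-\psi)(2-\psi)$ |

In each case $\beta\ge0$. The function $u=r^{-a}\psi$ solves a radial semilinear wave equation in the integer dimension $\beta+2a+2$, with nonlinearity smooth in $(r^2,u)$. In particular $R^{-a}\Psi(R)$ is smooth and even.

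There are $\psi_\infty$ and $\alpha\in(0,1)$ such that
$$D^i(\Psi-\psi_\infty)=O(R^{-\alpha})\ \text{ as }R\to\infty\quad(i\ge0),\qquad\operatorname{Re}\gamma\le1\ \text{ whenever }\gamma^2+\beta\gamma+G'(\psi_\infty)=0.\tag{6.2}$$

To see this, suppose first that $\beta=0$. The cases are (NLW) with $(n,p)=(3,5)$ or $(4,3)$, and (WM) with $n=2$. Then $\Psi$ is, respectively,
$$R^{1/2}W(R),\qquad R(1+R^2/8)^{-1},\qquad2\arctan(R/2).$$
The roots are $\pm\frac12$, $\pm1$ and $\pm1$.

If $\beta>0$, the stationary equation is a damped oscillator in the variable $\log R$. Its energy $\frac12(D\Psi)^2+\int_0^\Psi G$ decreases from the value $0$. So $\Psi$ is trapped in the potential well immediately to the right of $0$. This well contains exactly one equilibrium $\psi_\infty$, and $G'(\psi_\infty)>0$. Thus both roots have negative real part, and $\Psi$ converges to $\psi_\infty$ exponentially in $\log R$. This proves (6.2).

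### 6.2. A formal solution

We may assume that $\lambda$ is constant for large $t$. The Landau–Kolmogorov inequality on $(-\infty,t]$ and monotonicity give
$$|\lambda^{(j)}(t)|\le C_{j,\epsilon}\,\lambda(t)^{1-\epsilon}\qquad(j\ge1,\ \epsilon>0).$$
Let $\mathcal B$ be the algebra of polynomials in the functions $\lambda^{(j)}/\lambda$ on $t>0$. It is closed under differentiation, and each element is $O(\lambda^{-\epsilon})$ for every $\epsilon>0$.

For $k\ge0$, let $\mathcal A_k$ consist of the functions $\Theta(R)$ such that

- $R^{-a-2k}\Theta$ is smooth and even;
- $D^i\Theta=O(R^{2k-\alpha})$ at infinity, for all $i\ge0$.

Let $\mathcal P_k$ be the span of the functions $\lambda^{2k}b(t)\Theta(r/\lambda)$ with $b\in\mathcal B$ and $\Theta\in\mathcal A_k$. Put $\psi_0=\Psi(r/\lambda)$.

The operators $\partial_t$ and $D$ preserve $\mathcal P_k$. Moreover
$$\partial_t\psi_0\in\mathcal P_0,\qquad r^2\mathcal P_k\subset\mathcal P_{k+1},\qquad G^{(l)}(\psi_0)\,\mathcal P_{k_1}\cdots\mathcal P_{k_l}\subset\mathcal P_{k_1+\dots+k_l}\quad(l\ge2).$$
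The last inclusion uses that $R^{(l-1)a}G^{(l)}(\Psi)$ is smooth and even, which is immediate from the table.

For $\varphi\in\mathcal P_k$ and $0<\epsilon<\alpha$,
$$|\varphi|\lesssim r^{2k}\lambda^{-\epsilon}\min\{1,(\lambda/r)^\alpha\}\le r^{2k-\epsilon}.\tag{6.3}$$
The last bound is uniform in $t$. The first shows that, on $r>0$, $\varphi$ extends smoothly by zero to $t\le0$. Likewise $\psi_0$ extends smoothly by $\psi_\infty$.

Let $\mathcal L=D^2+\beta D+G'(\Psi)$. For $k\ge1$ and $\Phi\in\mathcal A_k$, the equation $\mathcal L\Theta=\Phi$ has a solution in $\mathcal A_k$. Indeed, the equation for $R^{-a}\Theta$ is a radial Poisson equation with smooth even potential. Its source is $R^{2k-2}$ times a smooth even function. The regular solution vanishing at the origin is therefore $R^{2k}$ times a smooth even function. At infinity, the bounds follow from (6.2) by variation of constants and Gronwall's inequality in $\log R$, since $2k-\alpha>1$.

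We can therefore define $\psi_k\in\mathcal P_k$ recursively by
$$\mathcal L\psi_k=r^2\partial_t^2\psi_{k-1}-[x^k]\,G\big(\psi_0+x\psi_1+\dots+x^{k-1}\psi_{k-1}\big),$$
where $[x^k]$ denotes the Taylor coefficient at $x=0$.

Now modify $G$ outside a neighbourhood of the closure of the range of $\Psi$, so that $G\in C_c^\infty$. This does not change the $\psi_k$. Put
$$\psi^N=\sum_{k=0}^N\psi_k,\qquad e_N=(D^2+\beta D-r^2\partial_t^2)\psi^N+G(\psi^N).$$
Taylor's formula and (6.3) give
$$\partial_t^jD^ie_N=O(r^{2N+2-\epsilon})\quad\text{on }\mathbb R\times(0,1],\qquad i,j\ge0.\tag{6.4}$$

### 6.3. The exact solution

Let $\sigma=(\beta+1)/2$. Then
$$r^{2-\sigma}(\partial_r^2-\partial_t^2)(r^\sigma z)=(D^2+\beta D-r^2\partial_t^2)z+\sigma(\sigma-1)z.$$
So $\psi^N+z$ solves (6.1), with the modified $G$, provided that
$$z=\mathcal K\big[\sigma(\sigma-1)z-G(\psi^N+z)+G(\psi^N)-e_N\big],\tag{6.5}$$
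where
$$\mathcal KS(t,r)=\frac1{2r^\sigma}\iint_{\Delta_{[t-r,t+r]}}(r')^{\sigma-2}S(t',r')\,dt'dr'.$$
In the norm $\|z\|_\gamma=\sup_{\mathbb R\times(0,1]}r^{-\gamma}|z|$, for $\gamma\ge1$, we have
$$\|\mathcal K\|\le\frac1{(\gamma+\sigma)(\gamma+\sigma-1)}.$$
Choose $\gamma_0$, independent of $N$, so that the right side of (6.5) has Lipschitz constant at most $1/2$ for all $\gamma\ge\gamma_0$. Let $2N+2>\gamma_0$. By (6.4), Picard iteration from zero converges to a solution $z_N$, in every norm with $\gamma_0\le\gamma<2N+2$.

Differentiate the iteration $j$ times in $t$. The highest derivative of $z$ appears with the same contraction factor. By (6.3), the other terms involving $z$ are bounded by $C_\epsilon r^{-\epsilon}\sum_{j'<j}|\partial_t^{j'}z|$, once the lower derivatives are known to be bounded. Induction on $j$ therefore bounds all time derivatives of the iterates in all these norms.

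The first $r$-derivative is estimated by differentiating $\mathcal K$, and the higher ones by using the differential equation. Thus $z_N$ is smooth for $r>0$, and
$$\partial_t^jD^iz_N=O(r^{2N+2-\epsilon}).\tag{6.6}$$
The function $\psi_{N+1}+z_{N+1}$ solves the same differential equation as $z_N$ and satisfies (6.6). Hence it solves (6.5), and equals $z_N$ by uniqueness. So $\psi=\psi^N+z_N$ is independent of $N$.

For $t>0$, the function $r^{-a}\psi^N$ is smooth and even in $r$. Since $N$ is arbitrary in (6.6), $u=r^{-a}\psi$ is smooth across the axis, and $u(t,0)=\lambda(t)^{-a}$. Also
$$\partial_t^jD^i(\psi-\psi_0)=O(r^{2-\epsilon})\quad\text{uniformly in }t.\tag{6.7}$$
In particular there is $r_1>0$ such that $\psi$ solves the unmodified equation for $0<r<r_1$ and all $t\in\mathbb R$.

It remains to extend $u$ to all of space. Multiply $(u,u_t)|_{t=0}$ by a cutoff that is compactly supported in $0<r<r_1$ and equals one on $[r_1/8,r_1/2]$. These data have a smooth compactly supported solution $\tilde u$ for $|t|\le t_0$, for some $0<t_0<r_1/16$. By finite speed of propagation, $\tilde u=u$ near $r_0:=r_1/4$. Use $u$ for $r\le r_0$ and $\tilde u$ for $r\ge r_0$. This proves Theorem 4. ∎

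For equation (1.1) we have $ru=r^{1/2}\psi$ and $r^{1/2}\psi_0=rW_\lambda$. By (6.7) and the bound $\partial_t\psi_0=O(r^{-\epsilon})$, the functions $\partial_r(ru-rW_\lambda)$ and $\partial_t(ru)$ are bounded on $r\le r_0$, uniformly in $t>0$. So the solution has bounded energy norm and concentrates one bubble at scale $\lambda$. This proves Theorem 3(b). ∎
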